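\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,enumitem}
\usepackage[margin=1in]{geometry}
\usepackage[colorlinks=true]{hyperref}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Corollary}[Theorem]{Corollary}
\numberwithin{equation}{section}
\setlist[enumerate]{label=$\mathrm{(\alph*)}$,leftmargin=8mm}
\def\C{\mathbb C}\def\Z{\mathbb Z}\def\N{\mathbb N}\def\Q{\mathbb Q}
\def\A{\mathbb A}\def\V{\mathbb V}\def\bF{\mathbb F}
\def\O{\mathcal O}\def\cC{\mathcal C}\def\tC{\widetilde{\mathcal C}}
\def\cK{\mathcal K}\def\cH{\mathcal H}\def\cI{\mathcal I}\def\cJ{\mathcal J}
\def\cR{\mathcal R}\def\KP{\mathcal{KP}}\def\fM{\mathfrak M}
\def\sP{\mathscr P}\def\sV{\mathscr V}\def\sE{\mathscr E}\def\sS{\mathscr S}
\def\sX{\mathscr X}\def\sY{\mathscr Y}\def\sM{\mathscr M}\def\sN{\mathscr N}
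\def\F{\mathsf F}\def\tF{\widetilde{\mathsf F}}\def\G{\mathsf G}
\def\m{\mathbf m}\def\r{\mathbf r}\def\La{\Lambda}
\def\bd{\overline\Delta}\def\bn{\overline\nabla}\def\hGO{\widehat G_{\mathcal O}}
\def\Gr{\mathrm{Gr}}\def\Coh{\operatorname{Coh}}\def\Hom{\operatorname{Hom}}
\def\Sym{\operatorname{Sym}}\def\Spec{\operatorname{Spec}}

\begin{document}

\title{Duality equivalences for Coulomb branches}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the category of Koszul-perverse sheaves attached to a simply laced Dynkin quiver and an arbitrary dimension vector is equivalent, as a graded monoidal abelian category, to a localized category of modules over the affine quiver Hecke algebra. This is a strong form of a conjecture of Cautis and Williams. We also show that the duality functor which Cautis and Vasserot construct for strictly dominant dimension vectors exists precisely for the dominant ones.
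\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $Q$ be a simply laced Dynkin quiver with vertex set $I$, and let $\alpha=\sum_i a_i\alpha_i\neq0$ be a dimension vector. Cautis and Williams \cite{CW2} categorify the associated K-theoretic Coulomb branch \cite{BFN} by a rigid monoidal abelian category $\cK_\alpha$ of Koszul-perverse sheaves. Let $\cC$ be the category of finite dimensional graded modules over the quiver Hecke algebra of the affinization of $Q$. For $\alpha$ strictly dominant, Cautis and Vasserot \cite{CV} construct an exact monoidal functor from $\cC$ to an enlargement $\KP_{X^{(\bullet)}}$ of $\cK_\alpha$. It takes simples to simples or zero, and it reaches every simple up to twist. We remove the hypothesis on $\alpha$, dispense with the enlargement, and identify the whole category.

\begin{Theorem}[cf. Thm. \ref{thm:equiv}]\label{thm:A}
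For every dimension vector $\alpha$ and every $\alpha$-pair $(w,v)$ there is an equivalence of graded monoidal abelian categories
\begin{equation}\label{eq:main}
\tF:\tC_{w,v}\xrightarrow{\ \sim\ }\cK_\alpha.
\end{equation}
\end{Theorem}

The notation in \eqref{eq:main} is as follows. An $\alpha$-pair consists of two affine Weyl group elements which differ by the translation $t_\alpha$ and satisfy a positivity condition (\S\ref{sec:roots}). Examples are $(t_{-\lambda},t_{-\mu})$ and $(t_{-\lambda}w_0,t_{-\mu}w_0)$, where $\lambda,\mu$ are dominant elements of the root lattice and $\lambda-\mu=\alpha$. Open Richardson varieties of this kind are identified with trigonometric zastava in \cite{FKRD}. The subcategory $\cC_{w,v}\subset\cC$ and its localization $\tC_{w,v}$ are those of Kashiwara, Kim, Oh and Park \cite{KKOP1,KKOP3}.

The category $\cK_\alpha$ is the one denoted $\KP^\eta_{G,N}$ in \cite{CW2}, that is, Koszul-perverse sheaves modulo Koszul shift. Its product is twisted by grading shifts as in \cite{CV}. The affine Grassmannian carries its natural non-reduced structure, and this matters for the theorem.

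Our second result gives the exact range in which the functor is defined on all of $\cC$. Here $L(\alpha_i+k\delta)$ is a root module, $\sP_{i,k}$ is a minuscule simple object, and the $\phi_i$ are invertible determinant objects (\S\ref{sec:notation}).

\begin{Theorem}[cf. Props. \ref{prop:dominant}, \ref{prop:sharp}]\label{thm:B}
The following are equivalent.
\begin{enumerate}
\item The weight $\alpha$ is dominant.
\item There is an exact monoidal functor $\cC\to\cK_\alpha$ which sends simples to simples or zero, and sends $L(\alpha_i+k\delta)$ to a shift of $\sP_{i,k}$ for all $i\in I$ and $k\ge0$.
\end{enumerate}
In this case one can take the composite of the localization $\cC\to\tC_{t_{-\alpha},1}$ with $\tF$. Every simple of $\cK_\alpha$ is then the image of a simple module, up to powers of the $\phi_i$.
\end{Theorem}

\subsection{Construction of the equivalence}

We use the main theorem of \cite{CV} for one auxiliary, very dominant, dimension vector $\kappa$. A factorization space is canonically trivial over a formal neighborhood of a point. Pushing forward along this trivialization moves the functor of \cite{CV} into $\cK_\kappa$ itself.

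To pass from $\kappa$ to $\alpha$ we put a Koszul-perverse t-structure on the Hall category of representations of $Q$ in torsion $\C[t]$-modules. Bounding the number of generators by $\alpha$ gives a quotient $\cH^\alpha$ of the heart, and we show that $\cH^\alpha$ is a full monoidal subcategory of $\cK_\alpha$. The positive loop half $\cC_+$ of $\cC$ lands in $\cH^\kappa$, so we can form
$$\F:\cC_+\to\cH^\kappa\to\cH^\alpha\subset\cK_\alpha.$$

Three things remain. We find the kernel of $\F$ from the classification of graded prime ideals of quantum Schubert cell algebras. We prove fullness by using $r$-matrices to show that the images of standard modules have simple heads. Essential surjectivity comes from a generation theorem for all objects of $\cK_\alpha$, not only the simple ones.

\subsection{Consequences and related work}

The simples of $\cC_{w,v}$ categorify a subset of the dual canonical basis \cite{KKOP1}. Also, $\cC_{w,1}$ is a monoidal categorification of a quantum cluster algebra \cite{KKKO2}. Hence Theorem \ref{thm:A} implies the following.

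\begin{Corollary}
For every $\alpha$, the simple objects of $\cK_\alpha$ categorify the localized dual canonical basis of a quantum affine open Richardson variety. If $\alpha$ is dominant, then $\cK_\alpha$ is a monoidal categorification of the quantum cluster algebra of the unipotent cell of $t_{-\alpha}$.
\end{Corollary}

Conjecture 1.8 of \cite{CW2} asks for a monoidal functor $\cC_{w,v}\to\KP^\eta_{G,N}$ which takes distinct simples to distinct simples and matches the two bases after localization. With the product normalized as in \cite{CV}, Theorem \ref{thm:A} proves this for all $\alpha$. In \cite[\S1.2]{CV} a sequel is announced, in which the functor of that paper is shown to induce a faithful functor $\tC_{w,v}\to\KP_{X^{(\bullet)}}$ that is bijective on simples. The idea of working with $\tC_{w,v}$ is thus due to these authors. We do not use the announced result.

In type $A_1$ the cluster structure was found in \cite{CW1} and the bases were matched in \cite{FF}. In the same type, \cite{SVV} gives a weakly monoidal equivalence with perverse coherent sheaves on nilpotent cones and compares it with the affine Grassmannian. Our embedding $\cH^\alpha\subset\cK_\alpha$ extends the functor of \cite{FF} to quivers, as asked for in \cite[\S1.2]{CV}. Relations between Hall algebras and Coulomb branches in K-theory and cohomology are studied in \cite{JN,BT}. Framed quivers are not treated here.

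\subsection{Structure of the paper}
\begin{itemize}[leftmargin=8mm]
\item \S\ref{sec:KLR} states the results we need on quiver Hecke algebras and finds generators of $\cC_+$.
\item \S\ref{sec:Coulomb} recalls $\cK_\alpha$ and the theorem of \cite{CV}, and removes the enlargement.
\item \S\ref{sec:Hall} embeds the Hall categories and proves the generation theorem.
\item \S\ref{sec:F} constructs $\F$, computes its kernel and proves fullness.
\item \S\ref{sec:equiv} deduces Theorems \ref{thm:A} and \ref{thm:B}.
\end{itemize}

Our abelian categories have finite length and a grading shift $\{1\}$, with which all functors commute. We write $\simeq$ for isomorphism up to this shift. A full subcategory of a monoidal category is \emph{closed} if it contains the unit and is stable under shifts, finite sums, subquotients and products. An exact functor $T$ \emph{lifts subobjects} if every subobject of $T(M)$ is the image of a subobject of $M$. It is an \emph{embedding} if it is also faithful. Embeddings are fully faithful and their images are stable under subquotients (Lemma \ref{lem:embedding}).

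\section{Affine quiver Hecke algebras}\label{sec:KLR}

\subsection{Affine roots and $\alpha$-pairs}\label{sec:roots}

Let $\Phi\subset\Phi_{\rm af}$ be the finite and affine root systems, and let $\delta$ be the minimal imaginary root. For $\beta\in\Z\Phi_{\rm af}$ let $\bar\beta\in\Z\Phi$ be its class modulo $\delta$. The translation by $\nu\in\Z\Phi$ acts on roots and on weights by
$$t_\nu\beta=\beta-(\beta,\nu)\delta,\qquad t_\nu\La\equiv\La+(\La,\delta)\nu\pmod{\delta}.$$
The affine Weyl group acts faithfully on weights modulo $\delta$. Put $\cI(w)=\Phi_{\rm af}^+\cap w\Phi_{\rm af}^-$. For dominant $\lambda\in\Z\Phi$ we have
\begin{equation}\label{eq:inv}
\cI(t_{-\lambda})=\{\gamma+k\delta\,;\,\gamma\in\Phi^+,\ 0\le k<(\lambda,\gamma)\}.
\end{equation}
Let $W^+$ be the set of $w$ with $\cI(w)\subset\Phi^++\N\delta$. A reduced word for $w\in W^+$ can be continued to one for $t_{-\lambda}$, for every sufficiently dominant $\lambda$. An \emph{$\alpha$-pair} is a pair $(w,v)$ of elements of $W^+$ with $v=t_\alpha w$.

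\begin{Lemma}\label{lem:pairs}
Let $(w,v)$ be an $\alpha$-pair and let $w<ws_j\in W^+$. Then $v<vs_j$, and $(ws_j,vs_j)$ is an $\alpha$-pair.
\end{Lemma}
\begin{proof}
The roots $v\alpha_j$ and $w\alpha_j$ agree modulo $\delta$, so $\overline{v\alpha_j}\in\Phi^+$. Thus $-v\alpha_j\notin\cI(v)$. So $v\alpha_j$ is positive and $\cI(vs_j)=\cI(v)\cup\{v\alpha_j\}$.
\end{proof}

Every $\alpha$-pair is therefore joined to $(t_{-\lambda},t_{\alpha-\lambda})$ by a chain of such steps, with $\lambda$ as dominant as we like. In particular $v\le w$.

\subsection{Standard modules}

Let $R=\bigoplus_\beta R(\beta)$ be the symmetric quiver Hecke algebra of \cite[\S2.2]{CV}, so that $\cC$ consists of its finite dimensional graded modules. An $R(\beta)$-module is said to have weight $\beta$. We write $M_z$ for the affinization of $M$, on which each $x_k$ acts as $x_k+z$, and put $M_{[n]}=M_z/z^nM_z$.

A word of $M$ is a sequence $\nu$ with $e(\nu)M\ne0$. The subcategory $\cC_w$ consists of the $M$ such that the weight of every final segment of every word lies in the cone spanned by $\cI(w)$. For $\cC_{w,v}\subset\cC_w$ one also requires the weights of initial segments to lie in the cone spanned by $\Phi_{\rm af}^+\cap v\Phi_{\rm af}^+$. These are monoidal Serre subcategories. In order to agree with \cite{CV} we have taken the mirror image of the convention of \cite{KKOP1}. Quoted results are translated by reversing words, which reverses products.

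Put $\cC_+=\bigcup_{w\in W^+}\cC_w$ and $A_w=K(\cC_w)\otimes\Q(q)$. Fix a reduced word $w=s_{i_1}\cdots s_{i_l}$ and let $\beta_k=s_{i_1}\cdots s_{i_{k-1}}\alpha_{i_k}$. Let $L_k\in\cC_w$ be the corresponding root module, of weight $\beta_k$. Ignoring shifts, for $\m\in\N^l$ we set
$$\bd(\m)=L_1^{\circ m_1}\circ\cdots\circ L_l^{\circ m_l},\qquad \bn(\m)=L_l^{\circ m_l}\circ\cdots\circ L_1^{\circ m_1}\simeq\bd(\m)^*.$$
Let $\Sigma_\m$ be the ring of polynomials in variables $z_{j,s}$, $1\le s\le m_j$, which are symmetric in $s$ for each $j$.

\begin{Proposition}[\cite{Mc,KM,Mu,KKOP1}]\label{prop:PBW}\hfill
\begin{enumerate}
\item Each $L_k$ is real and simple, and the $[L_k]$ generate $A_w$. The module $\bd(\m)$ has a simple head $L(\m)$. Up to shift these are the simples of $\cC_w$, without repetition.
\item We have $\La(L_k,L_j)=-(\beta_k,\beta_j)$ for $k<j$. If $m_j=0$ for all $j<k$, then $\La(L_k,L(\m))=\sum_jm_j\La(L_k,L_j)$.
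\item The product $(L_1)_z^{\circ m_1}\circ\cdots\circ(L_l)_z^{\circ m_l}$ is, $\Sigma_\m$-linearly, a sum of shifts of one module $\Delta(\m)$. This module is free of finite rank over $\operatorname{End}\Delta(\m)=\Sigma_\m$, and $\Delta(\m)\otimes_{\Sigma_\m}\C\simeq\bd(\m)$.
\item The quotient $R_w(\beta)$ of $R(\beta)$ which defines $\cC_w$ has a finite filtration by shifts of the $\Delta(\m)$. For the lexicographic order, $\Delta(\m)$ is the projective cover of $L(\m)$ among $R_w(\beta)$-modules whose composition factors $L(\m')$ all satisfy $\m'\le\m$.
\end{enumerate}
\end{Proposition}

Here $\La(-,-)$ is the degree of the renormalized $r$-matrix. By (a), the module $L(\alpha_i+k\delta)$ of \cite{CV} is, up to shift, the only simple of its weight in $\cC_+$.

\subsection{Localizations and prime ideals}

Let $v\le w$ and let $\La$ be a dominant affine weight. The determinantial module $M(w\La,v\La)\in\cC_{w,v}$ is simple of weight $v\La-w\La$. Its class is the quantum minor $D(w\La,v\La)$. The category $\tC_{w,v}$ is obtained by inverting these modules.

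\begin{Theorem}[\cite{KKOP2,KKOP3,KKOP4}]\label{thm:loc}\hfill
\begin{enumerate}
\item The category $\tC_{w,v}$ is rigid with simple unit, and its Grothendieck ring is a domain. The functor $\cC_{w,v}\to\tC_{w,v}$ is exact and faithful. Every object has the form $M\circ M(w\La,v\La)^{-1}$ with $M\in\cC_{w,v}$.
\item An exact monoidal functor on $\cC_{w,v}$ which makes all $M(w\La,v\La)$ invertible extends to an exact monoidal functor on $\tC_{w,v}$.
\item The functor $\cC_{w,v}\to\tC_{w,v}$ extends to an exact, monoidal, weight preserving functor $\mathsf Q:\cC_w\to\tC_{w,v}$. If $v=1$ it extends to such a functor $\cC\to\tC_{w,1}$, which sends simples to simples or zero.
\end{enumerate}
\end{Theorem}

\begin{Theorem}[{\cite{Y}, \cite[\S\S2.4, 2.5, 4]{LY}}]\label{thm:primes}
The prime ideals of $A_w$ which are homogeneous for the weight grading form a family $I_w(v)$ indexed by $v\le w$. We have $I_w(1)=0$, and the following hold.
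\begin{enumerate}
\item The minor $D=D(w\La,v\La)$ is not in $I_w(v)$. Modulo $I_w(v)$ we have $Dx=q^{\pm(w\La+v\La,\beta)}xD$ for $x$ of weight $\beta$, the sign being fixed by conventions.
\item We have $D(w\La,v'\La)\in I_w(v)$ unless the extremal vector $u_{v'\La}$ lies in $U_q^-u_{v\La}$. For regular $\La$ the latter condition means $v\le v'$.
\item If $w<ws_j$ and $v<vs_j$, then $I_{ws_j}(vs_j)\cap A_w=I_w(v)$.
\end{enumerate}
\end{Theorem}

\begin{Lemma}\label{lem:step}
Let $v\le w$, $w<ws_j$ and $v<vs_j$. Let $L=M(ws_j\La_j,w\La_j)$ be the last root module of $\cC_{ws_j}$, where $\La_j$ is the fundamental weight. Then
$$D(w\La_j,v\La_j)\,[L]\in A_w+I_{ws_j}(vs_j).$$
\end{Lemma}
\begin{proof}
Put $M=M(w\La_j,v\La_j)$. The head of $M\circ L$ is $M(ws_j\La_j,v\La_j)$ by \cite[\S4]{KKOP1}. Its class lies in $I_{ws_j}(vs_j)$ by Theorem \ref{thm:primes}(b), because $v\La_j-vs_j\La_j$ is a positive root.

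Since $M\in\cC_w$ and $L\in\cC_{ws_j,w}$, the Mackey formula shows that the restriction of $M\circ L$ to the parabolic subalgebra it is induced from is the simple module $M\boxtimes L$. This restriction kills no $L(\m)$ whose last exponent is positive. So all composition factors other than the head lie in $\cC_w$.
\end{proof}

\subsection{Generation of $\cC_+$}

\begin{Proposition}\label{prop:genC}
A closed subcategory $\cC'\subset\cC_+$ which contains $L(\alpha_i+k\delta)_{[n]}$ for all $i\in I$, $k\ge0$ and $n\ge1$ is equal to $\cC_+$.
\end{Proposition}
\begin{proof}
We induct on the height of the weight $\beta$. The algebra $R_+(\beta)=R_{t_{-\lambda}}(\beta)$ does not depend on $\lambda$ once $\lambda$ is sufficiently dominant. Let $J\subset R_+(\beta)$ be the common annihilator of the modules of weight $\beta$ in $\cC'$. It suffices to show that $J=0$. Indeed, $R_+(\beta)$ is finite dimensional below any given degree. So for $M\in\cC_+$ of weight $\beta$ there is then an $M'\in\cC'$ whose annihilator kills $M$, and $M$ is a subquotient of a sum of shifts of $M'$.

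If $\beta=\alpha_i+k\delta$, then $R_+(\beta)$ is a sum of shifts of $L(\beta)_z$, so $J=0$. Assume from now on that $\beta\neq 0$ is not of this form.

Let $M$ be a finite dimensional ungraded $R_+(\beta)$-module with a single central character, for which the eigenvalues of the $x_k$ are not all equal. Choose one eigenvalue $c$. Let $M'\subset M$ be the sum of the joint generalized eigenspaces of the $x_k$ for those sequences in which all occurrences of $c$ come first. It is a module over a proper parabolic subalgebra $R(\beta')\otimes R(\beta'')$. The intertwiner $\varphi_k$ is invertible on an eigenspace whose $k$th and $(k+1)$st eigenvalues differ. Hence $M'$ generates $M$, and if $\nu'\nu''$ is a word of $M'$ then $\nu''\nu'$ is a word of $M$. So $M'$ is a module over $R_+(\beta')\otimes R_+(\beta'')$, and $M$ is a quotient of a sum of copies of $R_+(\beta')\circ R_+(\beta'')$. By induction, $J$ kills $M$.

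By Krull's theorem, $J$ is thus supported on a line in the spectrum of the center of $R(\beta)$. On the other hand, Proposition \ref{prop:PBW}(c) shows that a nonzero submodule of $\Delta(\m)$ has support of dimension $\sum_jm_j$. Suppose $J\ne0$, and intersect it with the filtration of Proposition \ref{prop:PBW}(d). We find that $\beta$ is a root, and that every composition factor of $J$ is the root module of weight $\beta$. This holds for every reduced word of $t_{-\lambda}$.

Let $i$ be in the support of $\bar\beta$, and let $\mu\in\Z\Phi$ be a large multiple of the $i$th fundamental weight. Take $\lambda-\mu$ dominant, and choose a reduced word for $t_{-\lambda}$ which begins with one for $t_{-\mu}$. The root module of weight $\beta$ then lies in $\cC_{t_{-\mu}}$. By \eqref{eq:inv} all its words end with the letter $i$. This is absurd, since the support of $\bar\beta$ has at least two elements.
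\end{proof}

\section{Coulomb categories}\label{sec:Coulomb}

\subsection{General notation}\label{sec:notation}

Let $G=\prod_iGL_{a_i}$ and $N=\bigoplus_{i\to j}\Hom(\C^{a_i},\C^{a_j})$, and put $\O=\C[[t]]$. The derived stack $\cR/G_\O$ classifies pairs $(L_0,L)$ of representations of $Q$ in vector bundles of rank $\alpha$ on the formal disc, identified over the punctured disc. All sheaves are equivariant for the loop and scaling tori, with the weights of \cite[\S3.1]{CV}, and $\hGO$ is the extension of $G_\O$ by these tori. The Koszul-perverse heart $\KP\subset\Coh(\cR/\hGO)$ is a rigid monoidal category of finite length with renormalized $r$-matrices \cite{CW2}. It is graded by weights $d+k\delta\in\Z\Phi_{\rm af}$, where $d$ labels the component of $\Gr$ and $k$ is the weight of the diagonal $\C^\times\subset G$.

We make three normalizations. First, the product is twisted by a loop shift which is bilinear in the components $d$, as in \cite[\S5.2]{CV}. Second, we shift the heart on the component $d$ by $[-\frac12\sum_i(a_i-1)d_i]$. This is additive in $d$, so it leaves the monoidal category unchanged, and it removes half-integral shifts.

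Third, since $Q$ is a tree, some central cocharacter $\eta$ of $G$ acts on $N$ with weight one. The product of $\eta^{-1}$ with the scaling cocharacter is central and acts trivially. Its weights split $\KP$ into blocks, which the Koszul shift $[1]\langle-1\rangle$ permutes simply transitively. We let $\cK_\alpha$ be the block of weight zero. Undoing Koszul shifts is an exact monoidal functor $\KP\to\cK_\alpha$, which we apply without comment.

We need the following simple objects.
\begin{itemize}[leftmargin=8mm]
\item $\sP_{i,k}$, for $k\in\Z$, is the object $\sP_{e_i,k}$ of \cite[\S5.3]{CV}. Up to shift it is the line bundle $(L_0^{(i)}/L^{(i)})^k$ on the classical locus where $L\subset L_0$ has colength one at the vertex $i$. We set $\sP_{i,k}=0$ if $a_i=0$.
\item $\sV_i$ and $\phi_i$ are, up to shift, the unit tensored with $L_0^{(i)}/tL_0^{(i)}$ and with its determinant.
\item $\Theta$ is the structure sheaf of the classical locus $L=tL_0$. Convolution with $\Theta$ replaces $L$ by $tL$. So $\Theta$ is invertible, and it commutes with objects of any given weight up to a shift.
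\end{itemize}
By \cite[Lem.~5.11]{CV} there are maps, up to shifts,
\begin{equation}\label{eq:VP}
\sV_i*\sP_{i,k}\twoheadrightarrow\sP_{i,k+1}\hookrightarrow\sP_{i,k}*\sV_i.
\end{equation}

\subsection{Removing the factorization parameters}

Let $X=\A^1$. Let $\KP_{X^{(m)}}$ be the Koszul-perverse heart of the category of sheaves on the factorization version of $\cR/\hGO$ over $X^{(m)}$ which are supported over $0$. These categories carry external products $\circ$, see \cite[\S\S3.2, 3.3]{CV}. The next lemma is an instance of the canonical connection on a factorization space \cite[\S3.4]{BD}.

\begin{Lemma}\label{lem:crystal}
There are exact functors $p_*:\KP_{X^{(m)}}\to\KP$ which are left inverse to pushforward from the fiber over $0$ and which take $\circ$ to $*$, compatibly with associativity.
\end{Lemma}
\begin{proof}
An $A$-point of the formal neighborhood of $0\in X^{(m)}$ is a monic polynomial $f\in A[t]$ which equals $t^m$ modulo nilpotents. Each of $f$ and $t$ divides a power of the other. So the formal neighborhood of the divisor $f=0$ and its punctured version are the standard ones, given by $A[[t]]$ and $A((t))$.

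Hence, over the formal neighborhood of $0$, the factorization stack is canonically the product of its zero fiber with the base. The same holds for the convolution diagrams, and the unit correspondences used to define $\circ$ become identities. Thus $\circ$ is convolution in the fiber combined with pushforward along the addition of divisors. Let $p$ be the projection to the fiber. Then $p_*$ is monoidal and left inverse to the inclusion. It is t-exact because all simples of $\KP_{X^{(m)}}$ come from the fiber.
\end{proof}

The same applies over $X^m$. For $\sX\in\cK_\alpha$, the sheaf $\sX_z$ over $X$ is defined by a different trivialization, namely translation of the coordinate. We put $\sX_{[n]}=p_*(\sX_z/z^n)$. In other words, the formal additive group acts on $\cR/G_\O$ by translating $t$, and $\sX_{[n]}$ is the pushforward of $\C[z]/z^n\boxtimes\sX$ under the action map. It is an $n$-fold self-extension of $\sX$, flat over $\C[z]/z^n$. Restriction to the diagonal gives a $\C[z]$-bilinear surjection
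\begin{equation}\label{eq:affprod}
\sX_{[n]}*\sY_{[n]}\twoheadrightarrow(\sX*\sY)_{[n]}.
\end{equation}

Composing the duality functor of \cite{CV} with $p_*$ gives the following. It is the form in which we use their main theorem.

\begin{Theorem}[{\cite[Thm.~1.1, Cor.~4.6, Lem.~7.10]{CV}}]\label{thm:CV}
If $\kappa$ is a strictly dominant dimension vector, there is an exact, monoidal, weight preserving functor $\F_\kappa:\cC\to\cK_\kappa$ such that
\begin{enumerate}
\item $\F_\kappa(L)$ is simple or zero for every simple $L$,
\item $\F_\kappa(L_{[n]})\cong\F_\kappa(L)_{[n]}$, compatibly with $z$, for every simple $L$,
\item $\F_\kappa(L(\alpha_i+k\delta))\simeq\sP_{i,k}$ for $i\in I$ and $k\ge0$.
\end{enumerate}
\end{Theorem}

\subsection{Renormalized $r$-matrices}\label{sec:r}

We recall the construction from \cite[\S5]{CW1} and \cite[\S3.4]{CV}. Place $\sX$ at a variable point $u\in X$ and $\sY$ at the origin. For $u\ne0$, factorization gives an isomorphism $\sigma_{\sX,\sY}$ between their products in the two orders, natural in $\sY$. There is a unique integer $c=c(\sX,\sY)$ such that $u^c\sigma_{\sX,\sY}$ extends over $u=0$ with nonzero specialization. This specialization is $\r_{\sX,\sY}$. Its degree is
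\begin{equation}\label{eq:c}
\La(\sX,\sY)=2c(\sX,\sY)+\omega(d,d'),
\end{equation}
where $d,d'$ are the components of $\sX,\sY$, and $\omega$ is the skew-symmetric bilinear form coming from the twist of the product. If $\sY$ is placed at a variable point $z$, the same holds with $u-z$ in place of $u$.

\subsection{Objects which $q$-commute with the generators}\label{sec:central}

Localization to torus fixed points embeds $K(\cK_\alpha)\otimes\Q(q)$ in an Ore domain of difference operators $\bigoplus_\nu\Q(q)(y)\,\mathsf D^\nu$, see \cite[\S\S5, 6]{BFN} and \cite[\S8]{FT}. Here the $y_{i,r}$, $1\le r\le a_i$, are coordinates on the maximal torus of $G$, the index $\nu$ runs over its cocharacters, and $\mathsf D^\nu y_{i,r}=q^{\pm2\nu_{i,r}}y_{i,r}\mathsf D^\nu$ with a fixed sign. We use three properties of this embedding.
\begin{itemize}[leftmargin=8mm]
\item The unit tensored with a representation of $G$ goes to its character.
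\item $p_{i,k}=[\sP_{i,k}]$ equals $\sum_ry_{i,r}^k\zeta_{i,r}$, with $\zeta_{i,r}\in\Q(q)(y)^\times\mathsf D^{e_{i,r}}$.
\item A simple object with support $\overline{\Gr_\nu}$ has a nonzero coefficient of $\mathsf D^\nu$.
\end{itemize}
A linear form $\ell:\Z\Phi_{\rm af}\to\Z$ defines an automorphism $q^\ell$ of the fraction field, which multiplies elements of weight $\beta$ by $q^{\ell(\beta)}$. The $y_{i,r}$ have weight $\delta$. Let $\bF$ be the skew subfield generated by the $p_{i,k}$ with $0\le k<2a_i$.

\begin{Lemma}\label{lem:central}
Let $\sS\in\cK_\alpha$ be simple, and suppose that conjugation by $[\sS]$ agrees with $q^\ell$ on $\bF$. Then $\sS\simeq\Theta^n*\prod_i\phi_i^{n_i}$ for some integers $n,n_i$ with $2|n|=|\ell(\delta)|$.
\end{Lemma}
\begin{proof}
Fix $i$ with $a=a_i>0$ and drop it from the notation. The elementary symmetric functions $e_s$ of $y_1,\dots,y_a$ satisfy
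$$\sum_{s=0}^a(-1)^se_s\,p_{k+a-s}=0,\qquad0\le k<a.$$
We have $p_{j+k}=\sum_ry_r^j\,\zeta_r\,(q^{\mp2}y_r)^k$. So the matrix $(p_{j+k})_{0\le j,k<a}$ is a product of two Vandermonde matrices and a diagonal one, and it is invertible. It follows that $e_1\in\bF$.

Thus $[\sS]e_1=q^{\ell(\delta)}e_1[\sS]$ at every vertex. Every $\mathsf D^\nu$ which occurs in $[\sS]$ therefore has $\pm2\nu_{i,r}=\ell(\delta)$ for all $i,r$. So $\sS$ is supported at a single point $t^nL_0$, and it is $\Theta^n$ tensored with an irreducible representation of $G$. The character of this representation $q$-commutes with every $p_{i,0}$. Hence it is homogeneous in each $y_{i,r}$, so it is a monomial.
\end{proof}

\section{Hall categories}\label{sec:Hall}

In this section we construct a category which does not depend on $\alpha$ and compare it with $\cK_\alpha$.

\subsection{Koszul-perverse sheaves on linear stacks}

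By a \emph{base} we mean a stack $B=Y/\Gamma$ of the following kind. The scheme $Y$ has finite type and carries an equivariant ample line bundle $\mathscr L$. The affine group scheme $\Gamma$ has finitely many orbits, whose dimensions have constant parity on each connected component. The scaling torus is a direct factor of $\Gamma$ and acts trivially on $Y$. The Koszul-perverse heart $\KP(B)$ consists of the sums of Koszul shifts of middle perverse coherent sheaves \cite{AB} of scaling weight zero.

Let $E=[E^0\to E^1]$ be a complex of vector bundles on $B$ of scaling weight one, and let $\V(E)=E^0\times_{E^1}B$ be its derived total space. Write $i:\V(E)\to E^0$ for the inclusion and $s:B\to E^0$ for the zero section. We use the following from \cite[Thms.~3.1, 3.31]{CW2}.

The functor $U=s^*i_*$ is conservative, and $\Coh(\V(E))$ has a unique t-structure for which $U$ is t-exact. It is bounded and its heart $\KP(E)$ has finite length. Over an orbit $O$, the classical truncation of $\V(E)$ is a vector bundle. The simples of $\KP(E)$ are the objects $\sM$ such that, for some $O$,
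\begin{itemize}[leftmargin=10mm]
\item[(S1)] $\sM$ is supported over $\overline O$, and over $O$ it is a shift of the pullback of an irreducible equivariant bundle on $O$ to this classical truncation;
\item[(S2)] $\sM$ has no nonzero subobject or quotient supported over $\overline O\setminus O$.
\end{itemize}
If $\mathscr W$ is a bundle on $B$ of scaling weight $-k$, then tensoring with $\mathscr W[k]$ is t-exact.

\begin{Lemma}\label{lem:linear}\hfill
\begin{enumerate}
\item The t-structure depends only on the quasi-isomorphism class of $E$.
\item The functor $J=i^*s_*$ is t-exact. Condition {\rm(S2)} holds for $\sM$ if and only if it holds for $U(\sM)$.
\item Suppose $\O_B$ is perverse. Then every object of $\KP(E)$ is a subquotient of a sum of Koszul shifts of objects $J(V\otimes\mathscr L^{-k})$, where $V$ is a finite dimensional representation of $\Gamma$ of scaling weight zero.
\end{enumerate}
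\end{Lemma}
\begin{proof}
(a) Let $i':\V(E)\to E'^0$ come from a second presentation. Define $U''$ like $U$, using $(i,i'):\V(E)\to E^0\oplus E'^0$. The Koszul resolution of the graph of $i'$ gives $U''(\sM)$ a finite filtration with pieces $U(\sM)\otimes\bigwedge^k(E'^0)^\vee[k]$. So $U''$ is t-exact and kills no nonzero object of the heart. It therefore determines the t-structure. It is also symmetric in the two presentations.

(b) The object $UJ(\sN)$ is filtered by the $\sN\otimes\bigwedge^k(E^0\oplus E^1)^\vee[k]$, so $J$ is t-exact. By Grothendieck duality, the left and right adjoints of $U$ are $J(-\otimes\det E^m[-\operatorname{rk}E^m])$ for $m=0$ and $m=1$. Thus $U$ and both its adjoints are t-exact and do not increase supports. The claim on (S2) follows by adjunction.

(c) Since $U$ is faithful on the heart, the counit exhibits $\sM$ as a quotient of some $J(\sN)$ with $\sN\in\KP(B)$. We may assume that $\sN$ has scaling weight zero. Resolve it by a bounded above complex of sums of bundles $V\otimes\mathscr L^{-k}$, and truncate this complex far to the left. Then $\sN$ is the zeroth perverse cohomology of a bounded complex whose terms are perverse. So it is a subquotient of the term of degree zero.
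\end{proof}

\begin{Proposition}\label{prop:four}
Each of the following functors is t-exact and induces an embedding of Koszul-perverse hearts.
\begin{enumerate}
\item Pullback along $\V(E')\to\V(E)$, where $E$ is the quotient of $E'$ by a subbundle $K\subset E'^0$ killed by the differential.
\item Pushforward along $\V(E)\to\V(E')$, where $E^0=E'^0$ and $E^1\subset E'^1$ is a subbundle with quotient $K$.
\item Pushforward along the base change of a closed immersion of bases $B\to B'$.
\item Pullback along the base change of a gerbe of bases $h:B'=Y'/\Gamma'\to B$ such that $Y'\to B$ is smooth.
\end{enumerate}
In {\rm(c)} and {\rm(d)} the perversities are normalized compatibly.
\end{Proposition}
\begin{proof}
In (a) and (b) the functor does not change $U(\sM)$. In (c) and (d) it commutes with $U$. This gives t-exactness.

Condition (S1) is preserved in each case. For (d), note that a gerbe is bijective on orbits and surjective on stabilizers. By Lemma \ref{lem:linear}(b), condition (S2) can be checked on the base. There it amounts to strict bounds on stalks and costalks \cite[\S4]{AB}, and these are preserved by closed pushforward and smooth pullback. So simples go to simples. By Lemma \ref{lem:embedding} it remains to show that the functor is bijective on $\Hom(\sM,\sN)$ for $\sM,\sN$ in the heart.

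(a) The map $\pi$ in question is a $K$-torsor. So $\pi_*\pi^*\sN$ has an exhaustive filtration with pieces $\sN\otimes\Sym^kK^\vee$, $k\ge0$. The $k$th piece lies in Koszul-perverse degree $k$, so only $k=0$ contributes to $\Hom(\sM,\pi_*\pi^*\sN)$.

(b), (c) The map $\iota$ in question is a base change of a closed immersion $B\to Z$, where $Z=B\times_KB$ in (b) and $Z=B'$ in (c). The Postnikov filtration of $\O_{B\times_ZB}$ filters $\iota^*\iota_*\sM$ with pieces
$$\sM\otimes^{\mathbb L}\operatorname{Tor}_k^Z(\O_B,\O_B)[k],\qquad k\ge0.$$
Since $\sN$ is bounded, the tail of this filtration does not affect maps to $\sN$. In (b) the pieces are $\sM\otimes\Sym^kK^\vee[2k]$, which lie in Koszul-perverse degree $-k$. In (c) the Tor sheaves have resolutions by bundles of scaling weight zero, so the $k$th piece is built from objects of degree at most $-k$. In both cases only $k=0$ contributes to $\Hom(\iota^*\iota_*\sM,\sN)$.

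(d) Let $\mathscr G$ be the part of scaling weight zero of the direct image of $R\mathscr Hom(\sM,\sN)$ on $B$. It is a bounded below quasi-coherent complex, and its formation commutes with flat base change. Let $H^k(\mathscr G)$ be its lowest nonzero cohomology sheaf. A nonzero map from a bundle $\mathscr W$ of scaling weight zero to $H^k(\mathscr G)$ gives a nonzero map $\sM\otimes\mathscr W\to\sN[k]$. So $k\ge0$. The map on Hom spaces is therefore $H^0(B,H^0\mathscr G)\to H^0(B',h^*H^0\mathscr G)$, which is bijective because $h$ is a gerbe.
\end{proof}

We apply this to $\cR$. For graded lattices $L,L'$ write $N(L,L')=\bigoplus_{i\to j}\Hom_\O(L^{(i)},L'^{(j)})$. Let $Y\subset\Gr$ be a $\hGO$-stable closed subscheme of finite type. Let $N^-\subset N^+$ be equivariant families of lattices in $N((t))$ over $Y$, such that $N(L_0,L_0)$ and $N(L,L)$ lie between them. Put
\begin{equation}\label{eq:level}
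E(N^-,N^+)=\bigl[N(L_0,L_0)/N^-\to N^+/N(L,L)\bigr].
\end{equation}
The total spaces of these complexes are the finite dimensional approximations of $\cR$ used in \cite{CW2}. A sheaf on one of them gives a sheaf on $\cR$, by pullback to $N(L_0,L_0)\times_{N^+}N(L,L)$ followed by pushforward. In this way $\KP$ is the filtered colimit of the categories $\KP(E(N^-,N^+))$, along functors of types (a), (b) and (c). Hence
\begin{equation}\label{eq:levelemb}
\KP(E(N^-,N^+))\to\KP\quad\text{is an embedding.}
\end{equation}

\subsection{The functor $\Psi$}

For $d\in\N I$ let $\fM_d$ be the derived stack of representations $T$ of $Q$ in torsion $\C[t]$-modules of lengths $d_i$. It is the total space of the two-term complex
$$E_d=\bigoplus_{i\to j}R\Hom_{\C[t]}(T^{(i)},T^{(j)})\qquad\text{over}\qquad\prod_i\mathfrak{gl}_{d_i}/GL_{d_i}.$$
The loop and scaling tori act on $t$ and on the arrows as they do for $\cR$. Let $Z_d$ be the ring of invariant functions on $\prod_i\mathfrak{gl}_{d_i}$, and let $\mathfrak m$ be its graded maximal ideal. The closed substacks $B_{d,n}$ cut out by $\mathfrak m^n$ are bases. We normalize the perversity to be zero on the open orbit. Then $\O_{B_{d,n}}$ is perverse, being Cohen--Macaulay. The union over $n$ of the categories $\KP(E_d|_{B_{d,n}})$ is the heart of a t-structure on coherent sheaves on $\fM_d$ with nilpotent support. Let $\cH$ be the sum of these hearts over $d$, taken modulo Koszul shift as in \S\ref{sec:notation}.

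Let $\fM^\alpha\subset\fM$ be the open substack where each $T^{(i)}$ can be generated by $a_i$ elements. Define $B^\alpha_{d,n}$ and $\cH^\alpha$ accordingly.

The stack of short exact sequences is quasi-smooth over $\fM\times\fM$ and proper over $\fM$. Pullback and pushforward define the Hall product \cite{PS}. We attach the first factor to the quotient, and we twist by the same loop shifts as in $\cK_\alpha$. Subobjects and quotients of points of $\fM^\alpha$ lie in $\fM^\alpha$. So the product is also defined on $\fM^\alpha$, and restriction is monoidal.

Restriction to an open substack is a t-exact Verdier quotient, so it induces a Serre quotient of hearts. Thus, if $\kappa-\alpha\in\N I$,
\begin{equation}\label{eq:res}
\cH\to\cH^\kappa\to\cH^\alpha\quad\text{are essentially surjective and lift subobjects.}
\end{equation}

We have $\fM_{\alpha_i}=\Spec\C[z]\times B\C^\times$. Let $\sE_{i,k}$ be the line bundle $(T^{(i)})^k$ on it.

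\begin{Theorem}\label{thm:Psi}
The Hall product is t-exact, and there is a monoidal embedding $\Psi:\cH^\alpha\to\cK_\alpha$. It preserves weights, commutes with the action of the formal additive group, and satisfies $\Psi(\sE_{i,k}/z^n)\simeq(\sP_{i,k})_{[n]}$.
\end{Theorem}
\begin{proof}
Put $\mathcal B=N_\O/G_\O$. Let $\mathcal Z$ be the derived ind-stack of morphisms $L\to L_0$ between points of $\mathcal B$ which are invertible over the punctured disc. There are maps
$$\fM^\alpha\xleftarrow{\ h\ }\mathcal Z\xrightarrow{\ \iota\ }\cR/G_\O,$$
where $h$ takes the cokernel $T=L_0/L$. We set $\Psi=\iota_*h^*$.

We first show that $\Psi$ is an embedding. Let $Y\subset\Gr$ be the closed subscheme of those $L\subset L_0$ for which $L_0/L$ is a point of $B^\alpha_{d,n}$. The map $Y\to B^\alpha_{d,n}$ is smooth and surjective, since a point of a fiber is a choice of $a_i$ generators of each $T^{(i)}$. Over a local ring, two surjections from a finite free module onto a given module differ by an automorphism of the source. Hence $Y/G_\O\to B^\alpha_{d,n}$ is a gerbe.

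Over $Y/G_\O$ the stack $\mathcal Z$ is $N(L_0,L_0)\times_{N(L,L_0)}N(L,L)$. Take
\begin{equation}\label{eq:natural}
N^-=N(L_0,L),\qquad N^+=N(L,L_0).
\end{equation}
Then \eqref{eq:level} is the complex $\bigoplus_{i\to j}[\Hom(L_0^{(i)},T^{(j)})\to\Hom(L^{(i)},T^{(j)})]$, which is quasi-isomorphic to the pullback of $E_d$. The map $h$ is the quotient by $N^-$ followed by the projection to $\V(E_d)$. By Lemma \ref{lem:linear}(a), $\Psi$ is thus the composite of a functor as in Proposition \ref{prop:four}(d) with \eqref{eq:levelemb}. So it is t-exact and an embedding.

Next we show that $\Psi$ is monoidal. Convolution is pullback along the diagonal of $\mathcal B$, followed by pushforward along composition. The same formula defines a product on $\mathcal Z$. The map $\iota$ respects source, target and composition, so $\iota_*$ is monoidal by base change. A factorization $L\to L_1\to L_0$ is the same thing as a subrepresentation of $L_0/L$. So the composition map $\mathcal Z\times_{\mathcal B}\mathcal Z\to\mathcal Z$ is the base change along $h$ of the stack of short exact sequences. Proper base change gives $h^*(\sM*\sN)\cong h^*\sM*h^*\sN$. The analogous Cartesian square for three-step filtrations gives compatibility with associativity.

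Any given $\fM_d$ lies in $\fM^\alpha$ for large $\alpha$. Since $\Psi$ is conservative, t-exact and monoidal, the t-exactness of the Hall product follows from that of convolution. The remaining assertions hold because $h$ and $\iota$ are equivariant, and because $h^{-1}(\{0\}\times B\C^\times)$ is the classical locus which carries $\sP_{i,k}$.
\end{proof}

From now on we regard $\cH^\alpha$ as a closed subcategory of $\cK_\alpha$.

\subsection{Generation}

\begin{Proposition}\label{prop:genH}
A closed subcategory of $\cH$ which contains $\sE_{i,k}/z^n$ for all $i\in I$, $k\in\Z$ and $n\ge1$ is equal to $\cH$.
\end{Proposition}
\begin{proof}
Call the subcategory $\cH'$. Fix $d$ and put $m=\sum_id_i$. Consider a product $\sE=\sE_{i_1,k_1}*\cdots*\sE_{i_m,k_m}$ on $\fM_d$. Since the Hall product is t-exact, the derived tensor product $\sE\otimes_{\C[z_1,\dots,z_m]}-$ is an exact functor from finite dimensional graded modules to $\cH$. It lands in $\cH'$, because it does so on $\C[z_1,\dots,z_m]/(z_1^n,\dots,z_m^n)$. As $\C[z_1,\dots,z_m]$ is free over $Z_d$, we get $\sE\otimes_{Z_d}W\in\cH'$ for every finite dimensional graded $Z_d$-module $W$.

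Let $V$ be a representation of $\prod_iGL_{d_i}$, and form $\sM=J(V\otimes\O)$ on the whole of $\fM_d$. Then $W\mapsto\sM\otimes_{Z_d}W$ is also an exact functor to $\cH$. By Lemma \ref{lem:linear}(c) it suffices to show that $\sM\otimes Z_d/\mathfrak m^n\in\cH'$.

Let $D\in Z_d$ be the discriminant of $t$ acting on $\bigoplus_iT^{(i)}$. Over $D\ne0$ the complex $E_d$ is acyclic, and $\sM$ is a sum of cohomological shifts of vector bundles. This locus has a finite \'etale cover $\pi$ by the product of $B(\C^\times)^m$ with an affine scheme, and the direct images of the characters of $(\C^\times)^m$ are restrictions of products $\sE$. Any bundle $\mathscr W$ on the locus is a summand of $\pi_*\pi^*\mathscr W$, hence of a sum of such restrictions. Clearing denominators, we find that some power $D^b$, acting on $\sM$, factors through a sum $\sE'$ of cohomological and equivariant shifts of products $\sE$.

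Tensor this factorization with $W=Z_d/\mathfrak m^{n'}$ and take zeroth Koszul-perverse cohomology. The image of $D^b$ on $\sM\otimes W$, which is $\sM\otimes D^bW$, is then a subquotient of an object of $\cH'$. For large $n'$ the module $D^bW$ surjects onto a shift of $Z_d/\mathfrak m^n$.
\end{proof}

The next result extends \cite[Prop.~8.4]{CV} from simple objects to all objects.

\begin{Theorem}\label{thm:genK}
Let $\cJ\subset\cK_\alpha$ be a closed subcategory which is stable under duals and contains $(\sP_{i,k})_{[n]}$ for all $i\in I$, $k\in\Z$ and $n\ge1$. Then $\cJ=\cK_\alpha$.
\end{Theorem}
\begin{proof}
By Proposition \ref{prop:genH} and \eqref{eq:res}, $\cJ$ contains $\cH^\alpha$. For $n\ge1$, the object $\Theta^n$ is the simple of $\cH^\alpha$ attached to the trivial bundle on the orbit of $T=L_0/t^nL_0$. Tensoring it with $T^{(i)}$ and convolving with $\Theta^{-n}$, we see that $\cJ$ contains the unit tensored with $L_0^{(i)}/t^nL_0^{(i)}$. Together these form a faithful representation of $G(\O/t^n)$. As $\cJ$ is closed and stable under duals, it contains the unit tensored with any finite dimensional representation $V$ of $\hGO$. So $\cJ$ is stable under $V\otimes-$.

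Now let $\sM\in\cK_\alpha$ be supported on one component. It comes from the approximation \eqref{eq:level} over some $Y_0$, with $N^\pm=t^{\mp m}N_\O$. Replacing $\sM$ by $\sM*\Theta^n$ replaces $L$ by $t^nL$, and it changes neither $m$ nor $N(L,L)$. For large $n$, the scheme $t^nY_0$ lies in one of the schemes $Y$ from the proof of Theorem \ref{thm:Psi}, and on $t^nY_0$ we have
$$N(L_0,L)\subset t^mN_\O,\qquad t^{-m}N_\O\subset N(L,L_0).$$
So $\sM*\Theta^n$ comes from the approximation \eqref{eq:natural} over $Y$, that is, from the pullback of $E_d$ to $Y/G_\O$.

The sheaf $\O_Y$ is perverse and $\mathscr L=\bigotimes_i\det T^{(i)}$ is ample on $Y$. By Lemma \ref{lem:linear}(c), $\sM*\Theta^n$ is a subquotient of a sum of objects $V\otimes\Psi(J(\mathscr L^{-k}))$. These lie in $\cJ$, and hence so does $\sM$.
\end{proof}

\section{The functor $\F$}\label{sec:F}

\subsection{Definition}

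Choose a strictly dominant $\kappa\in\Z\Phi$ with $\kappa-\alpha\in\N I$. The modules of $\cC_+$ which $\F_\kappa$ sends into $\cH^\kappa$ form a closed subcategory. By Theorems \ref{thm:CV} and \ref{thm:Psi} it contains every $L(\alpha_i+k\delta)_{[n]}$. By Proposition \ref{prop:genC} it is all of $\cC_+$. We define
\begin{equation}\label{eq:F}
\F:\cC_+\xrightarrow{\ \F_\kappa\ }\cH^\kappa\to\cH^\alpha\subset\cK_\alpha.
\end{equation}
This functor is exact, monoidal and weight preserving, and it inherits properties (a)--(c) of Theorem \ref{thm:CV}. Let $f$ be the induced map of Grothendieck rings over $\Q(q)$.

\subsection{The kernel}

Recall the skew field $\bF$ from \S\ref{sec:central}.

\begin{Lemma}\label{lem:kernel}
Let $w\in W^+$. Let $\G:\cC_w\to\cK_\alpha$ be an exact, monoidal, weight preserving functor which sends simples to simples or zero, and let $g$ be the induced map on $A_w$. Assume that the skew field generated by $g(A_w)$ contains $\bF$. Then $\ker g=I_w(v)$ with $v=t_\alpha w$. Moreover, for each dominant $\La$ there are integers $n_i$ with
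$$\G(M(w\La,v\La))\simeq\Theta^{(\La,\delta)}*\textstyle\prod_i\phi_i^{n_i}.$$
\end{Lemma}
\begin{proof}
The target of $g$ is a domain, so $\ker g=I_w(v)$ for some $v\le w$. By Theorem \ref{thm:primes}(a), the object $\sS=\G(M(w\La,v\La))$ is nonzero, hence simple. Conjugation by $[\sS]$ agrees with $q^\ell$ on $g(A_w)$, and therefore on $\bF$, where $\ell=\pm(w\La+v\La,-)$. Lemma \ref{lem:central} gives $\sS\simeq\Theta^n*\prod_i\phi_i^{n_i}$ with $|n|=(\La,\delta)$.

Comparing weights, we get $v\La-w\La\equiv n\alpha$ modulo $\delta$. Every weight $\beta$ of $\cC_+$ has $\bar\beta\in\N I$, so $n\ge0$. Thus $v\La\equiv t_\alpha w\La$ modulo $\delta$ for all dominant $\La$, and $v=t_\alpha w$.
\end{proof}

\begin{Proposition}\label{prop:kernel}
Let $(w,v)$ be an $\alpha$-pair. The skew field generated by $f(A_w)$ contains $\bF$. Consequently $\ker f\cap A_w=I_w(v)$, and the objects $\F(M(w\La,v\La))$ are invertible.
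\end{Proposition}
\begin{proof}
The second sentence follows from the first by Lemma \ref{lem:kernel}. If $w=t_{-\lambda}$ with $(\lambda,\alpha_i)\ge2a_i$ for all $i$, then $f(A_w)$ contains the generators of $\bF$. By Lemma \ref{lem:pairs} it suffices to pass from $(ws_j,vs_j)$ down to $(w,v)$. Theorem \ref{thm:primes}(c) gives $\ker f\cap A_w=I_w(v)$, so $f(D(w\La_j,v\La_j))\ne0$. Lemma \ref{lem:step} now shows that $f(A_w)$ and $f(A_{ws_j})$ generate the same skew field.
\end{proof}

\subsection{Fullness}

In this subsection we study $\F_\kappa$ on $\cC_{t_{-\kappa}}$, with a fixed reduced word for $t_{-\kappa}$. Proposition \ref{prop:kernel}, applied to the $\kappa$-pair $(t_{-\kappa},1)$, shows that $\F_\kappa$ is injective on $K(\cC_{t_{-\kappa}})$. So it is faithful on $\cC_{t_{-\kappa}}$ and sends non-isomorphic simples to non-isomorphic simples.

Put $\sX_k=\F_\kappa(L_k)$ and $\sS(\m)=\F_\kappa(L(\m))$. Each $\sX_k$ is real and simple. The image of $\r_{L_k,L(\m)}$ is nonzero, so it is a multiple of $\r_{\sX_k,\sS(\m)}$ by \cite[Prop.~A.8]{CV}. Hence the formulas of Proposition \ref{prop:PBW}(b) also hold for the $\sX_k$ and $\sS(\m)$.

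\begin{Lemma}\label{lem:proper}
The object $\F_\kappa(\bd(\m))$ has a simple head, and $\F_\kappa(\bn(\m))$ has a simple socle.
\end{Lemma}
\begin{proof}
We induct on $\sum_jm_j$. Let $k$ be the first index with $m_k>0$, and let $\m'$ be obtained by lowering $m_k$ by one. The two objects are $\sX_k*\F_\kappa(\bd(\m'))$ and $\F_\kappa(\bn(\m'))*\sX_k$. The function $\La(\sX_k,-)$ takes the same value $\sum_jm'_j\La(\sX_k,\sX_j)$ on $\F_\kappa(\bd(\m'))$, on $\F_\kappa(\bn(\m'))$ and on $\sS(\m')$. Now apply Lemma \ref{lem:head}.
\end{proof}

To treat self-extensions we need a first order deformation of this lemma. Let $\xi:\Sigma_\m\to\C[\epsilon]$ be a surjective graded homomorphism to the dual numbers, and put $\Delta_\xi=\Delta(\m)\otimes_{\Sigma_\m}\C[\epsilon]$.

\begin{Lemma}\label{lem:deformed}
The object $\sY=\F_\kappa(\Delta_\xi)$ has a simple head.
\end{Lemma}
\begin{proof}
Let $2r$ be the degree of $\epsilon$. Then $\xi(\sum_sz_{j,s}^r)=b_j\epsilon$ for scalars $b_j$ which are not all zero, and $\xi$ kills the other power sums of positive degree. We induct on the number of nonzero $m_j$. Let $k$ be the first index with $m_k>0$, and put $\sX=\sX_k$ and $\sS=\sS(\m)$.

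Both $\epsilon\sY$ and $\sY/\epsilon\sY$ are shifts of $\F_\kappa(\bd(\m))$, which has simple head $\sS$. Suppose that the head $\mathscr H$ of $\sY$ is not simple. Since $\mathscr H/\epsilon\mathscr H\simeq\sS$, we then have $\mathscr H\simeq\sS\otimes\C[\epsilon]$, compatibly with $\epsilon$.

\emph{Step 1: a relation from the center.} The function $\operatorname{tr}(t^r|T^{(i)})$ is a natural endomorphism of the identity of $\cH^\kappa$. It is additive under products, and it kills semisimple objects because it has positive degree. It therefore acts on $(\sX_j)_{[n]}$ as $z^r$ times the coefficient of $\alpha_i$ in $\bar\beta_j$. So it acts on $\sY$ as $\epsilon$ times the coefficient of $\alpha_i$ in $\sum_jb_j\bar\beta_j$. It kills $\mathscr H$ and $\epsilon$ does not. Hence $\sum_jb_j\bar\beta_j=0$.

Put $c_j=c(\sX,\sX_j)$ for $j\ge k$. We have $\La(\sX,\sX)=0$ and $(\beta_k,\beta_k)=2$. So \eqref{eq:c} and Proposition \ref{prop:PBW}(b) give
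$$2c_j=2\delta_{jk}-(\bar\beta_k,\bar\beta_j)-\omega(\bar\beta_k,\bar\beta_j).$$
The last two terms are linear in $\bar\beta_j$, and therefore
\begin{equation}\label{eq:bk}
\textstyle\sum_jc_jb_j=b_k.
\end{equation}

\emph{Step 2: the $r$-matrix of $\sX$ and $\sY$.} Form the ordered product of copies of the $\sX_j$ placed at variable points $z_{j,s}$. Restrict it to the finite scheme $\Spec(\C[z_{j,s}]\otimes_{\Sigma_\m}\C[\epsilon])$ and apply $p_*$. By Theorem \ref{thm:CV}(b) and Proposition \ref{prop:PBW}(c), the result is a sum of shifts of $\sY$.

Now place $\sX$ at $u$. The factorization isomorphism which moves $\sX$ across the product becomes regular after multiplication by $\prod_{j,s}(u-z_{j,s})^{c_j}$, since it is then the composite of the renormalized maps for the individual factors. The trivialization in Lemma \ref{lem:crystal} is still available in the presence of the extra point $u$, and it respects factorization. Put $c=\sum_jm_jc_j$. By \eqref{eq:bk},
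$$\xi\Bigl(\prod_{j,s}(u-z_{j,s})^{c_j}\Bigr)=u^c\Bigl(1-\frac{b_k}r\,u^{-r}\epsilon\Bigr).$$
We conclude that
\begin{equation}\label{eq:sigma}
u^c\sigma_{\sX,\sY}=\Bigl(1+\frac{b_k}r\,u^{-r}\epsilon\Bigr)\mathbf R,
\end{equation}
where $\mathbf R$ is regular at $u=0$ and commutes with $\epsilon$. Its specialization $\mathbf R_0$ reduces modulo $\epsilon$ to $\r_{\sX,\sY/\epsilon\sY}$.

\emph{Step 3: $b_k=0$.} Otherwise \eqref{eq:sigma} shows that $\r_{\sX,\sY}$ is a nonzero multiple of $\epsilon\mathbf R_0$, and that $\La(\sX,\sY)=\La(\sX,\sS)+2r$. Since $\La(\sX,\mathscr H)=\La(\sX,\sS)$, property (R2) of Appendix \ref{app} says that the composite of $\epsilon\mathbf R_0$ with $\sY*\sX\to\mathscr H*\sX$ is zero. So the composite of $\r_{\sX,\sY/\epsilon\sY}$ with the projection to $\sS*\sX$ is zero. This contradicts (R2), because $\La(\sX,\sY/\epsilon\sY)=\La(\sX,\sS)$.

\emph{Step 4: conclusion.} Let $\m'$ be obtained from $\m$ by setting $m_k=0$. By Step 3, $\xi$ factors through a surjection $\xi':\Sigma_{\m'}\to\C[\epsilon]$. This is already a contradiction if $\m'=0$. Otherwise $\sY\simeq\sX^{*m_k}*\sY'$, where $\sY'=\F_\kappa(\Delta_{\xi'})$ has simple head $\sS(\m')$ by induction. By \eqref{eq:sigma},
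$$\La(\sX,\sY')=\La(\sX,\sY)=\textstyle\sum_jm_j\La(\sX,\sX_j).$$
This is also the value of $\La(\sX,-)$ on $\sS(\m'+ae_k)$ for every $a\ge0$. Applying Lemma \ref{lem:head} $m_k$ times, we find that $\sY$ has a simple head, contrary to our assumption.
\end{proof}

\begin{Proposition}\label{prop:full}
The functor $\F_\kappa:\cC_{t_{-\kappa}}\to\cK_\kappa$ is an embedding. Consequently $\F:\cC_{t_{-\kappa}}\to\cK_\alpha$ lifts subobjects.
\end{Proposition}
\begin{proof}
By Lemma \ref{lem:embedding} it suffices to show that $\F_\kappa(M)$ does not split when $M$ is a non-split extension with head $L(\m)$ and socle a shift of $L(\m')$. We use Proposition \ref{prop:PBW}(c) and (d).

If $\m'<\m$, then $M$ is a quotient of $\Delta(\m)$. As $L(\m)$ occurs only once in $M$, it is a quotient of $\bd(\m)$. If $\m'>\m$, then by duality $M$ is a submodule of a shift of $\bn(\m')$. In both cases Lemma \ref{lem:proper} applies.

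If $\m'=\m$, then $M$ is a quotient of $\Delta(\m)$, and the graded space $\Hom(\Delta(\m),M)$ is a two dimensional quotient of $\Sigma_\m$. So $M$ is a quotient of some $\Delta_\xi$, and Lemma \ref{lem:deformed} applies.

The last claim follows from \eqref{eq:F}, \eqref{eq:res} and Theorem \ref{thm:Psi}.
\end{proof}

\section{The equivalence}\label{sec:equiv}

\subsection{Arbitrary dimension vectors}

Fix an $\alpha$-pair $(w,v)$, and choose $\kappa$ in \eqref{eq:F} so dominant that $\cC_w\subset\cC_{t_{-\kappa}}$.

\begin{Theorem}\label{thm:equiv}
The restriction of $\F$ to $\cC_{w,v}$ extends to a monoidal equivalence $\tF:\tC_{w,v}\to\cK_\alpha$.
\end{Theorem}
\begin{proof}
An exact monoidal extension $\tF$ exists by Proposition \ref{prop:kernel} and Theorem \ref{thm:loc}(b). It lifts subobjects by Proposition \ref{prop:full}, because every object of $\tC_{w,v}$ comes from $\cC_{w,v}$ up to an invertible factor. It is faithful, because the unit embeds in the product of any nonzero object with its dual. So $\tF$ is an embedding, and its image $\cJ$ is closed and stable under duals. We verify the remaining hypothesis of Theorem \ref{thm:genK} in three steps. Put $K=K(\cJ)\otimes\Q(q)$, and note that a simple object lies in $\cJ$ as soon as its class lies in $K$.

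\emph{Step 1: $f(A_w)\subset K$.} Consider the functor $\mathsf Q$ of Theorem \ref{thm:loc}(c). Its kernel on $A_w$ is a graded prime ideal $I_w(v')$ which contains no $D(w\La,v\La)$. By Theorem \ref{thm:primes}(b) we have $v'\le v$. The ideals $I_w(-)$ increase with the Bruhat order \cite[\S2.4]{LY}, so this kernel is contained in $I_w(v)\subset\ker f$.

Given $M\in\cC_w$, there are $\La$ and $M'\in\cC_{w,v}$ with $\mathsf Q(M\circ M(w\La,v\La))\cong\mathsf Q(M')$. Hence $f([M])=f([M'])\,f(D(w\La,v\La))^{-1}\in K$.

\emph{Step 2: $\sP_{i,k}\in\cJ$ for all $k\in\Z$.} Let $(w',v')$ be an $\alpha$-pair with $f(A_{w'})\subset K$, and let $w'<w's_j\in W^+$. The object $\F(M(w'\La_j,v'\La_j))$ is invertible by Proposition \ref{prop:kernel}. It lies in $\cJ$, and so does its inverse. Lemma \ref{lem:step} then gives $f(A_{w's_j})\subset K$. By Step 1 and Lemma \ref{lem:pairs}, we get $f(A_{t_{-\lambda}})\subset K$ for all sufficiently dominant $\lambda$. Thus $\sP_{i,k}\in\cJ$ for $k\ge0$.

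If $a_i>0$, then \eqref{eq:VP} and adjunction give inclusions, up to shifts,
$$\sV_i\subset\sP_{i,1}*{}^{\rm L}\sP_{i,0},\qquad\sP_{i,k-1}\subset{}^{\rm R}\sV_i*\sP_{i,k}.$$
Here ${}^{\rm L}$ and ${}^{\rm R}$ denote the two duals. This takes care of $k<0$.

\emph{Step 3: $\sS_{[n]}\in\cJ$ for every simple $\sS\in\cJ$.} We can write $\sS*\F(C)\cong\F(L)$, where $C=M(w\La,v\La)$ and $L\in\cC_{w,v}$ is simple. The objects $\F(C)_{[n]}\cong\F(C_{[n]})$ and $\F(L)_{[n]}\cong\F(L_{[n]})$ lie in $\cJ$. The surjection \eqref{eq:affprod} is adjoint to a $\C[z]$-linear map
$$\sS_{[n]}\to\F(L)_{[n]}*{}^{\rm L}\bigl(\F(C)_{[n]}\bigr).$$
If its kernel were nonzero, it would contain the simple object $\ker z=z^{n-1}\sS_{[n]}$. Then $z^{n-1}$ would kill $\F(L)_{[n]}$, which it does not. So the map is injective and $\sS_{[n]}\in\cJ$.
\end{proof}

\subsection{Dominant dimension vectors}

We first show that the values of a functor as in Theorem \ref{thm:B} on two more simple modules are forced. These are the modules $L(\delta_i)$ and $L(\delta-\alpha_i)$ of \cite[\S2.3]{CV}.

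\begin{Lemma}\label{lem:forced}
Let $\G$ be a functor as in Theorem $\ref{thm:B}${\rm(b)}. Then for all $i\in I$ we have $a_i>0$, $\G(L(\delta_i))\simeq\sV_i$ and $\G(L(\delta-\alpha_i))\simeq{}^{\rm L}\sP_{i,-1}$.
\end{Lemma}
\begin{proof}
Choose $j$ with $a_j>0$, so that $\G(L(\alpha_j+\delta))\ne0$. This module is a quotient of a product in which every $L(\alpha_i)$ occurs. So every $\sP_{i,0}$ is nonzero, and $a_i>0$.

By \cite[Prop.~2.6]{CV} there are surjections, up to shifts,
$$L(\delta_i)\circ L(\alpha_i)\to L(\alpha_i+\delta),\qquad L(\delta-\alpha_i)\circ L(\alpha_i)\to L(\delta_i).$$
By \eqref{eq:VP} and adjunction there are also surjections $\sV_i*\sP_{i,0}\to\sP_{i,1}$ and ${}^{\rm L}\sP_{i,-1}*\sP_{i,0}\to\sV_i$. Since $\sP_{i,0}$ is real, a simple object $\sS$ is determined by the head of $\sS*\sP_{i,0}$ \cite[Prop.~A.10]{CV}. Both identifications follow.
\end{proof}

\begin{Proposition}\label{prop:dominant}
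Let $\alpha$ be dominant, and let $\G$ be the composite $\cC\to\tC_{t_{-\alpha},1}\xrightarrow{\tF}\cK_\alpha$. Then $\G$ satisfies Theorem $\ref{thm:B}${\rm(b)}. Up to powers of the $\phi_i$, every simple of $\cK_\alpha$ is the image of a simple module.
\end{Proposition}
\begin{proof}
By Theorem \ref{thm:loc}(c), $\G$ is exact, monoidal and weight preserving, and it sends simples to simples or zero. The induced ring map $g$ agrees with $f$ on $A_{t_{-\alpha}}$. Consider a chain of $\alpha$-pairs $(w',v')$ which starts at $(t_{-\alpha},1)$. By Proposition \ref{prop:kernel} and Lemma \ref{lem:kernel}, both $f$ and $g$ have kernel $I_{w'}(v')$ on $A_{w'}$. Lemma \ref{lem:step} then shows, one step at a time, that $f=g$ on $A_{w'}$. Thus $\G(L(\alpha_i+k\delta))\simeq\sP_{i,k}$ for all $k\ge0$.

Call a simple object reached if it is the image of a simple module up to powers of the $\phi_i$. Composition factors of products of reached objects are reached. By Lemma \ref{lem:forced} and the dual of \eqref{eq:VP}, the object ${}^{\rm L}\sP_{i,k}$ is reached for every $k<0$.

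By Proposition \ref{prop:genH}, $\Theta$ is a composition factor of a product of objects $\sP_{i,k}$. Tensoring with $\bigotimes_i(\det T^{(i)})^{-n}$ is a monoidal autoequivalence of $\cH^\alpha$. So for large $n$, the object $\Theta*\prod_i\phi_i^{-n}$ is a composition factor of such a product with all $k<0$. Taking duals, we see that $\Theta^{-1}$ is reached. Finally, by Theorem \ref{thm:equiv} and Lemma \ref{lem:kernel}, every simple is the product of a reached object with a nonpositive power of $\Theta$.
\end{proof}

\begin{Proposition}\label{prop:sharp}
If a functor $\G$ as in Theorem $\ref{thm:B}${\rm(b)} exists, then $\alpha$ is dominant.
\end{Proposition}
\begin{proof}
Fix $i$, and put $\sP=\sP_{i,0}$ and $\sY={}^{\rm L}\sP_{i,-1}$. Apply $\G$ to the two identities in \cite[Prop.~2.6(d)]{CV}. By Lemma \ref{lem:forced} we get classes $x_1,x_2,x_3$ of objects such that
$$[\sP*\sY]=q^2x_1+x_2+qx_3,\qquad[\sY*\sP]=x_1+q^2x_2+qx_3.$$
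Up to shift, the head of $\sP*\sY$ occurs exactly once in each product, and the two occurrences differ by the shift $\La(\sP,\sY)$ \cite[Props.~A.2, A.4, A.8]{CV}. Hence $\La(\sP,\sY)\le2$.

Suppose that $m=-(\alpha,\alpha_i)\ge1$. By \cite[Cor.~5.14, Lem.~5.15]{CV} we have $\sY\simeq{}^{\rm R}\sP_{i,m-1}*\psi_i^{-1}$, where $\psi_i$ is an invertible object with $\La(\psi_i,\sP)=4$. Using \cite[Props.~5.16, A.10]{CV} we find
$$\La(\sP,\sY)=\La(\sP_{i,m-1},\sP)+\La(\psi_i,\sP)=2(m-1)+4>2.$$
This is a contradiction.
\end{proof}

\appendix

\section{Embeddings and renormalized $r$-matrices}\label{app}

Simple objects in our categories have only scalar endomorphisms.

\begin{Lemma}\label{lem:embedding}
Let $T$ be an exact functor between abelian categories of finite length.
\begin{enumerate}
\item If $T$ is an embedding, then it is fully faithful and its image is stable under subquotients.
\item Suppose $T$ sends non-isomorphic simples to non-isomorphic simples, and non-split extensions of two simples to non-split extensions. Then $T$ is an embedding. This applies in particular if $T$ is fully faithful and preserves simplicity.
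\end{enumerate}
\end{Lemma}
\begin{proof}
(a) The claim on the image is clear. The graph of a map $TM\to TM'$ is the image of a subobject of $M\oplus M'$. By faithfulness this subobject projects isomorphically onto $M$, so it is the graph of a map $M\to M'$.

(b) The functor kills no simple, so it is faithful. For $L$ simple, the map $\Hom(L,M)\to\Hom(TL,TM)$ is bijective. This follows from the five lemma by induction on the length of $M$, using a simple subobject of $M$. A simple subobject of $TM$ is isomorphic to some $TL$, so it lifts to $M$. Dividing by it and inducting on length, we lift every subobject.
\end{proof}

Let $\sX\in\cK_\alpha$ be real and simple. We use the following standard facts, see \cite[\S4]{CW1}, \cite[App.~A]{CV} and \cite[\S3]{KKKO1}. Shifts are omitted.
\begin{itemize}[leftmargin=10mm]
\item[(R1)] The map $\r_{\sX,\sX}$ is a nonzero scalar. The map $\r_{\sX,\sY*\sY'}$ is the composite of $\r_{\sX,\sY}$ and $\r_{\sX,\sY'}$. In particular $\La(\sX,-)$ is additive.
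\item[(R2)] If $\sY'\subset\sY$, then $\r_{\sX,\sY}$ maps $\sX*\sY'$ into $\sY'*\sX$. Let $\sN$ be a nonzero subobject or quotient of $\sY$. The induced map $\sX*\sN\to\sN*\sX$ is $\r_{\sX,\sN}$ if $\La(\sX,\sN)=\La(\sX,\sY)$, and it is zero otherwise.
\item[(R3)] Suppose $\sM\subset\sY_1*\sY_2$ and $\sN\subset\sY_2*\sY_3$ satisfy $\sY_1*\sN\subset\sM*\sY_3$. Then, by rigidity, there is $\sY'\subset\sY_2$ with $\sN\subset\sY'*\sY_3$ and $\sY_1*\sY'\subset\sM$.
\end{itemize}
The next lemma adapts the argument of \cite{KKKO1} and the treatment of normal sequences in \cite{KK}.

\begin{Lemma}\label{lem:head}
Let $\sX$ be real and simple, let $\sS$ be simple, and let $\sY$ satisfy $\La(\sX,\sY)=\La(\sX,\sS)$. If $\sS$ is the head of $\sY$, then $\sX*\sY$ has a simple head. If $\sS$ is the socle of $\sY$, then $\sY*\sX$ has a simple socle.
\end{Lemma}
\begin{proof}
Write $\r=\r_{\sX,\sY}$. In the first case, let $\sM\subset\sX*\sY$ be a proper subobject. By (R1) and (R2), $\sX*\r(\sM)\subset\sM*\sX$. By (R3) there is $\sY'\subset\sY$ with $\r(\sM)\subset\sY'*\sX$ and $\sX*\sY'\subset\sM$. Then $\sY'\ne\sY$, so $\sM$ is killed by the composite $\sX*\sY\to\sY*\sX\to\sS*\sX$. This composite is nonzero by (R2), so its kernel is the unique maximal subobject.

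In the second case, let $0\ne\sN\subset\sY*\sX$. By (R1) and (R2), $\sX*\sN\subset\r^{-1}(\sN)*\sX$. By (R3) there is $\sY'$ with $\sN\subset\sY'*\sX$ and $\r(\sX*\sY')\subset\sN$. Then $\sY'\supset\sS$. So every such $\sN$ contains $\r(\sX*\sS)$, which is nonzero by (R2).
\end{proof}

\end{document}
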